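\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\calX}{\mathcal X}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\sB}{\mathscr B}
\newcommand{\sG}{\mathscr G}
\newcommand{\sV}{\mathscr V}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{$p$-adic density of rational points on del Pezzo surfaces of degree 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

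\begin{abstract}
We consider the del Pezzo surfaces of degree $1$ over $\Q$ given by
\[
w^2=z^3+a(x,y)z^2+b(x,y)z+xy\,c(x,y),
\]
where $a,b,c$ are binary forms of degrees $2,4,4$. This family dominates the moduli space, and almost all of its members have Galois group $W(E_8)$. For every odd prime $p$, we prove that $X(\Q)$ is dense in $X(\R)\times X(\Q_p)$ for $100\%$ of these surfaces $X$. For any finite set of places, we prove that the closure of $X(\Q)$ almost always has nearly full Tamagawa measure.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $X$ be a smooth projective variety over $\Q$ with a rational point. For a finite set $S$ of places of $\Q$, put $\Q_S:=\prod_{v\in S}\Q_v$. We say that $X$ satisfies \defi{weak approximation at $S$} if $X(\Q)$ is dense in $X(\Q_S)$. For geometrically rational surfaces, Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer--Manin obstruction accounts for every failure of this property; see~\cite{CT}. In particular, it should hold for all $S$ when $\Br X=\Br\Q$.

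The conjecture is least understood for del Pezzo surfaces of degree $1$. V\'arilly-Alvarado~\cite{VA08} showed that the obstruction does occur on minimal surfaces of this degree, and observed that it vanishes for the generic diagonal one. Positive results have mostly concerned the Zariski topology. Zariski density of $X(\Q)$ is known in various families \cite{SvL,Bul,DW}, and conditionally in others~\cite{VA11}. Unirationality is known for surfaces with a conic bundle~\cite{KM} and for the Jacobian surfaces of~\cite{CLOP}; in both cases the Galois group acts on the Picard group through a proper subgroup of the Weyl group $W(E_8)$. To our knowledge, no surface with group $W(E_8)$ was known to have $p$-adically dense rational points for any prime $p$.

We study the smooth surfaces
\begin{equation}\label{E:family}
X_\ba\colon\quad w^2=z^3+a(x,y)z^2+b(x,y)z+xy\,c(x,y)
\end{equation}
in $\PP_\Q(1,1,2,3)$, where $\ba=(a,b,c)\in\Z^{13}$ is a triple of binary forms of degrees $2,4,4$. Over $\overline\Q$, every del Pezzo surface of degree $1$ can be written in this way. We order the surfaces by the natural height
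\[
|\ba|:=\max\big(\|a\|^{1/2},\|b\|^{1/4},\|c\|^{1/6}\big),
\]
where $\|\cdot\|$ is the largest absolute value of a coefficient. A property holds for \defi{almost all} $\ba$ if the proportion of those $\ba$ with $|\ba|\le H$ that have it tends to $1$ as $H\to\infty$. Almost all $X_\ba$ have Galois group $W(E_8)$, and hence Picard rank $1$ and $\Br X_\ba=\Br\Q$ (see \S\ref{SS:family}). We prove the following.

\begin{theorem}\label{T:main}
Let $p$ be an odd prime. For almost all $\ba$, the set $X_\ba(\Q)$ is dense in $X_\ba(\R)\times X_\ba(\Q_p)$.
\end{theorem}

For an arbitrary finite set $S$, which may contain $2$, we obtain weak approximation up to a set of small measure. Let $\mu_S$ be the Tamagawa measure on $X_\ba(\Q_S)$, scaled to have mass $1$ (see \S\ref{SS:notation}).

\begin{theorem}\label{T:measure}
Let $S$ be a finite set of places and let $\varepsilon>0$. For almost all $\ba$, the closure of $X_\ba(\Q)$ in $X_\ba(\Q_S)$ contains an open set of $\mu_S$-measure greater than $1-\varepsilon$.
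\end{theorem}

Both theorems are unconditional. They fall short of the conjecture in three ways: the exceptional set of $\ba$ depends on the places chosen, Theorem~\ref{T:main} treats one prime at a time, and it omits the prime $2$. We explain the last two restrictions in Remark~\ref{R:limits}.

The proofs have an analytic part and a geometric part. A second moment computation, in the spirit of Browning, Le Boudec and Sawin~\cite{BLS}, shows that almost all $X_\ba$ have rational points near any prescribed local point. This reaches only a fixed precision. To reach arbitrary precision we move these points along curves of genus $1$. The idea that two genus one fibrations produce real and $p$-adic open sets in the closure of the rational points comes from work on K3 surfaces by Logan, McKinnon and van Luijk~\cite{LMvL} and by Swinnerton-Dyer~\cite{SD}. The extra pencils that we use are Halphen pencils attached to torsion points, which Bulthuis~\cite{Bul} applied to Zariski density.

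Two pencils suffice for Theorem~\ref{T:measure}. They do not suffice for Theorem~\ref{T:main}, because multiplication cannot bring us closer to a point whose order is divisible by $p$ in both pencils. We use three pencils, and we show that such coincidences can be avoided.

Let $X$ be a del Pezzo surface of degree $1$, with anticanonical point $O$ and Bertini involution $\iota$. The fixed locus of $\iota$ consists of $O$ and a curve $C$ of genus $4$. Given $Q\ne O$ and a general $P\in C$, there is a unique curve in $|{-2K_X}|$ that is singular at $P$ and passes through $Q$. Let $\Gamma_P(Q)$ be its normalization.

\begin{theorem}\label{T:torsion}
Let $X$ be a general del Pezzo surface of degree $1$, in the sense of \S\ref{SS:general}, over an algebraically closed field $k$ of characteristic $0$. Let $P$ be the generic point of $C$. For \emph{every} $Q\in X(k)$ other than $O$, the curve $\Gamma_P(Q)$ has genus $1$, and the class of $Q-\iota Q$ in its Jacobian either has infinite order or is killed by $2$.
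\end{theorem}

In \S\ref{S:background} we collect the geometry that we need. In \S\ref{S:moments} we find rational points in prescribed neighborhoods. We prove Theorem~\ref{T:torsion} in \S\ref{S:torsion} and apply it to the family~\eqref{E:family} in \S\ref{S:three}. Theorems~\ref{T:measure} and~\ref{T:main} are proved in \S\ref{S:closure}.

\subsection{Notation}\label{SS:notation}
We write $F$ or $F_\ba$ for the right hand side of~\eqref{E:family}. Let $B\subseteq\mathbb A^{13}_\Q$ be the open set where $X_\ba$ is smooth and $b(1,0)b(0,1)\ne0$, and let $\calX\to B$ be the universal surface.

At the real place we always rescale by the height bound $H$. That is, we replace $\ba$ by $(a/H^2,b/H^4,c/H^6)$ and $(z,w)$ by $(z/H^2,w/H^3)$. We assume throughout that $\infty\in S$. Thus $\ba$ determines a point $\ba_S\in B(\Q_S)$, and $X_\ba(\Q_S)$ is the fiber of $\calX(\Q_S)$ over it. As $H\to\infty$, the points $\ba_S$ become equidistributed in
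\[
D_S:=B(\Q_S)\cap\Big((-1,1)^{13}\times\prod_{p\in S}\Z_p^{13}\Big)
\]
for the Haar measure of mass $1$. We write $\Omega_\ba$ for the closure of $X_\ba(\Q)$ in $X_\ba(\Q_S)$.

On the chart $x=1$, the measure $\mu_S$ is proportional to the product over $v\in S$ of
\[
\frac{dy\,dz}{|w|_v\max(1,|y|_v,|z|_v^{1/2})}.
\]
We use only that it varies continuously with the surface and that curves have measure $0$.

\section{Background}\label{S:background}

In this section $X\colon w^2=F(x,y,z)$ is a del Pezzo surface of degree $1$ over a field of characteristic $0$, with $F$ monic in $z$. A general reference is~\cite{Dem}.

\subsection{The bianticanonical map}
The system $|{-2K_X}|$ presents $X$ as a double cover of the quadric cone $\calQ=\PP(1,1,2)\subseteq\PP^3$, with covering involution $\iota\colon w\mapsto-w$. The point $O=[0:0:1:1]$ lies over the vertex. We identify the curve $C=\{w=0\}$ with the smooth branch curve $\{F=0\}$ in $\calQ$. The planes that miss the vertex are those of the form $z=q(x,y)$, with $q$ a quadratic form.

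We call the members of $|{-K_X}|$ \defi{fibers}. They are the Weierstrass cubics lying over the rulings of $\calQ$, and they have origin $O$. A fiber is singular exactly at the points where its ruling is tangent to $C$.

\subsection{General surfaces}\label{SS:general}
A plane $z=q(x,y)$ is \defi{tritangent} if $F(x,y,q)$ is a square over the algebraic closure. There are $120$ such planes, corresponding to the pairs of exceptional curves exchanged by $\iota$ \cite[Theorem 1.2]{VA08}. We say that $X$ is \defi{general} if all its singular fibers are nodal and each tritangent plane touches $C$ at three distinct points.

Both conditions hold on a dense open set of moduli. For the second, note that the surfaces with a chosen exceptional curve form the irreducible family $w^2=z(z^2+az+b)+h^2$, and that the general cubic form $h$ is separable.

\subsection{Pencils of genus one}\label{SS:pencils}
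Let $P\in C$ be a smooth point of its fiber, and let $\ell(x,y)$ be a linear form vanishing at $P$. The planes that contain the tangent line $T_PC$ and miss the vertex have equations $z=q$ with $q=q_0+\lambda\ell^2$. For each of them we have $F(x,y,q)=\ell^2R(x,y)$, with $R$ a quartic form. The curve
\[
\Gamma\colon\quad u^2=R(x,y)
\]
maps to $X$ by $z=q$, $w=\ell u$. Its image is a member of $|{-2K_X}|$ that is singular at $P$. Away from $\ell=0$ we identify $\Gamma$ with this image.

Each point $Q$ with $\ell(Q)\ne0$ lies on exactly one of these curves. Let $U_P$ be the open set of those $Q$ for which the quartic $R$ is separable. For $Q\in U_P$ the curve is $\Gamma_P(Q)$, and it has genus $1$. Put
\[
\sigma_P(Q):=[Q-\iota Q]\in\Pic^0\Gamma_P(Q).
\]

The surface~\eqref{E:family} has the rational points $P_1=[1:0:0:0]$ and $P_2=[0:1:0:0]$ on $C$. For $i=1,2$ we write $U_i$, $\Gamma_i(Q)$ and $\sigma_i$ for the objects attached to $P_i$, and we speak of \defi{pencil $i$}. Pencil $0$ is $|{-K_X}|$. Thus $U_0$ is the set of points $Q\ne O$ whose fiber $\Gamma_0(Q)$ is smooth, and $\sigma_0(Q):=[Q-\iota Q]=2Q$. We use the same notation on the total space $\calX$.

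In all three cases $\iota$ acts as $-1$ on the Jacobian, so
\begin{equation}\label{E:shift}
\sigma_i(Q+e)=\sigma_i(Q)+2e\qquad\text{for } e\in\Pic^0\Gamma_i(Q).
\end{equation}
For every integer $n$, the rule $Q\mapsto Q+n\sigma_i(Q)$ is a morphism $U_i\to X$ over the ground field.

\subsection{Torsion sections}\label{SS:narrow}
Let $J$ be an elliptic curve with nonconstant $j$-invariant over the function field of a curve over $k=\overline k$. We use two standard facts.

\begin{enumerate}
\item A torsion point of $J$ that lies in the identity component of the N\'eron model at every place is zero. Indeed, a nonzero point of this kind has positive height, by~\cite[Theorem 8.6]{Shi}.
\item Let $J$ be the Jacobian of $\Gamma$. Suppose that, in some flat proper birational model of $\Gamma$ at a place, two points $Q,Q'$ specialize to smooth points of the special fiber that lie on the same irreducible component. Then $[Q-Q']$ lies in the identity component at that place. Indeed, on a resolution of the model, $Q-Q'$ has degree $0$ on every component; now apply~\cite[9.5, Theorem 4]{BLR}.
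\end{enumerate}

\subsection{The generic member of the family}\label{SS:family}
We call $\ba$ \defi{generic} if its $13$ coordinates are algebraically independent over $\Q$. Here is one way to produce such a point. Take $w^2=z^3+fz+g$, where $f$ and $g$ have independent transcendental coefficients. Choose two independent generic points of $C$. Then make a generic change of coordinates, linear in $(x,y)$ and of the form $z\mapsto z+q(x,y)$, that moves them to $P_1$ and $P_2$. All the choices are parametrized by an irreducible variety, which dominates $B$. Hence the resulting $\ba$ is generic.

The surface $w^2=z^3+fz+g$ has Galois group $W(E_8)$ over $\Q(f,g)$, since some specializations do~\cite{VAZ}. The choices above generate a regular extension of $\Q(f,g)$, so the generic $X_\ba$ has the same group. By Hilbert irreducibility, so does $X_\ba$ for all $\ba$ outside a thin set, and thin sets have density $0$ by~\cite[Theorem 3.6.2]{Ser}. For these surfaces $\Pic X_\ba\cong\Z$ and
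\[
\Br X_\ba/\Br\Q\cong(E_8\otimes\Q/\Z)^{W(E_8)}=0.
\]

\section{Finding rational points in prescribed neighborhoods}\label{S:moments}

The goal of this section is the following statement.

\begin{proposition}\label{P:points}
Let $W\subseteq\calX(\Q_S)$ be open, and let $K\subseteq D_S$ be a compact subset of the image of $W$. Then almost all $\ba$ have the following property: if $\ba_S\in K$, then $X_\ba(\Q)$ meets $W$.
\end{proposition}

\subsection{Setup}
Until \S\ref{SS:proofpoints} we assume that $S$ contains all primes up to some $L\ge10$. Fix $\xi\in W$ lying over $\bb\in D_S$. After moving $\xi$ in its fiber, we may represent each $\xi_v$ by coordinates $(x_v,y_v,z_v,w_v)$ that are nonzero, and integral if $v$ is finite.

Fix a small box $I\subseteq\R^{13}$ containing $\bb_\infty$, a small box $I'\subseteq\R^3$ around $(x_\infty,y_\infty,z_\infty)$, and a positive integer $m$, supported on $S$, that is divisible by a large power of each prime of $S$. Define a positive integer $m'$, supported on $S$, by
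\[
v_p(m')=v_p(m)-v_p(2w_p).
\]
We take $m$ so divisible that $v_p(m')$ exceeds the valuations of $x_p$, $y_p$, $z_p$ and $2w_p$. Implied constants may depend on all these data, except in the term $O(1/L)$, where the constant is absolute.

Let $\sB$ be the set of $\ba\in\Z^{13}$ whose rescaling lies in $I$ and which satisfy $\ba\equiv\bb_p\bmod m\Z_p$ for $p\in S$. We write $\EE$ for the average over $\ba\in\sB$. Put
\[
T:=H^{11/10},\qquad Y:=H^{10}.
\]
Let $\sV$ be the set of $P=(x,y,z)\in\Z^3$ such that
\begin{itemize}
\item $(x/T,\,y/T,\,z/(HT)^2)\in I'$;
\item $P\equiv(x_p,y_p,z_p)\bmod m\Z_p$ for $p\in S$;
\item no prime outside $S$ divides two of $x,y,z$.
\end{itemize}
For large $H$, the third condition retains at least half of the triples allowed by the first two. Hence $\#\sV\asymp H^2T^4$. For $\ba\in\sB$ and $P\in\sV$, the number $F_\ba(P)$ is positive, has size $\asymp(HT)^6$, and is congruent to $w_p^2$ modulo $m\Z_p$.

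Put $\theta(n):=2m'\sqrt n/m$ if $n=w^2$ for an integer $w$ that has the sign of $w_\infty$ and satisfies $w\equiv w_p\bmod m'\Z_p$ for $p\in S$. Otherwise put $\theta(n):=0$. Define
\[
\theta_P(\ba):=\theta(F_\ba(P)),\qquad N(\ba):=\sum_{P\in\sV}\theta_P(\ba).
\]
If the boxes are small enough and $m$ is divisible enough, then $N(\ba)>0$ implies that $X_\ba(\Q)$ meets $W$.

\begin{lemma}\label{L:squares}
Let $A\asymp(HT)^6$ be a positive integer with $A\equiv w_p^2\bmod m\Z_p$ for $p\in S$. Let $1\le r\ll T^2$, and let $r'$ be the part of $r$ prime to $S$. The average of $\theta(A+mn)$ over the integers $n\equiv n_0\bmod r$ in $[0,Y)$ is
\[
(1+o(1))\,\#\{w\bmod r' : w^2\equiv A+mn_0\},
\]
uniformly in $A$, $r$ and $n_0$.
\end{lemma}

\begin{proof}
For $p\in S$ we have
\[
(w_p+m'u)^2=w_p^2+2w_pm'\Big(u+\frac{m'}{2w_p}u^2\Big).
\]
The last factor permutes the residues modulo every power of $p$. Hence the relevant $w$ form $\rho$ classes modulo $m'r$, where $\rho$ is the cardinality in the statement. They range over an interval of length $(1+o(1))mY/(2\sqrt A)\asymp H^{3.7}$, whereas $m'r\ll H^{2.2}$. The sum of the weights is therefore $(1+o(1))\rho Y/r$.
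\end{proof}

\subsection{Points on different fibers}
Let $P=(x,y,z)$ and $P'=(x',y',z')$ be points of $\sV$ with $D:=xy'-x'y\ne0$. Let $d(P,P')$ be the part of $\gcd(D,\,zx'y'-z'xy)$ prime to $S$. For integral binary quartic forms $\beta$ and $\gamma$, put
\[
\psi(\beta,\gamma):=\big(z\beta(x,y)+xy\,\gamma(x,y),\ \ z'\beta(x',y')+x'y'\gamma(x',y')\big).
\]
Adding $(0,m\beta,m\gamma)$ to $\ba$ adds $m\psi(\beta,\gamma)$ to $(F_\ba(P),F_\ba(P'))$. Let $\Lambda\subseteq\Z^2$ be the image of $\psi$.

\begin{lemma}\label{L:lattice}
\leavevmode
\begin{enumerate}
\item $\Lambda$ contains $c_0D\Z^2$, for a fixed positive integer $c_0$ supported on $S$.
\item Let $p\notin S$ and $k=v_p(d(P,P'))$. Then $\Lambda\otimes\Z_p=\{(n,n'):n'\equiv un\bmod p^k\}$ for some unit $u$.
\item Every element of $\Lambda\cap[0,Y)^2$ is $\psi(\beta,\gamma)$ for some $\beta,\gamma$ with $\|\beta\|\ll H^{2.2}$ and $\|\gamma\|\ll H^{5.6}$.
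\end{enumerate}
\end{lemma}

\begin{proof}
Let $\operatorname{ev}\colon\Z^5\to\Z^2$ be the evaluation of quartic forms in the variables $s,t$ at $(x,y)$ and $(x',y')$. It sends $(y's-x't)s^3$ to $(Dx^3,0)$, and it sends $(y's-x't)t^3$ to $(Dy^3,0)$. The integers $\gcd(x,y)$ and $\gcd(z,xy)$ divide a fixed integer supported on $S$. By symmetry, the image of $\operatorname{ev}$ contains $c_1D\Z^2$ for a fixed $c_1$ supported on $S$, and (1) follows.

Let $p\notin S$. The first component of $\psi$ is the tensor product of the functional $(z,xy)$ with evaluation at $(x,y)$, and both factors are primitive over $\Z_p$. The same holds for the second component. The two components are proportional modulo $p^j$ if and only if their respective factors are, that is, if and only if $p^j\mid d(P,P')$. This gives (2).

For (3), consider a point $(n,n')$ in the image of $\operatorname{ev}$. The forms above give a real preimage of size $\ll\max(|n|,|n'|)/(|D|T^2)$. The real kernel is spanned by the integral forms $(ys-xt)(y's-x't)s^jt^{2-j}$, which have size $\ll T^2$. Hence there is an integral preimage of size
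\[
\ll T^2+\frac{\max(|n|,|n'|)}{|D|T^2}.
\]
Now take any preimage $(\beta,\gamma)$ under $\psi$. We may change $\operatorname{ev}(\beta)$ by any element of $c_1D(xy\Z\times x'y'\Z)$, and compensate by changing $\operatorname{ev}(\gamma)$. Thus we may assume that $\operatorname{ev}(\beta)\ll|D|T^2$, and then $\operatorname{ev}(\gamma)\ll Y/T^2+|D|(HT)^2$. The displayed bound gives $\|\beta\|\ll T^2$ and $\|\gamma\|\ll T^2+Y/T^4+H^2$.
\end{proof}

Let $g$ be the multiplicative function with $g(p^k)=2p^{\lfloor k/2\rfloor}$ for $k\ge1$. For odd $p$, a residue modulo $p^k$ has at most $g(p^k)$ square roots.

\begin{lemma}\label{L:moments}
Uniformly in $P,P'\in\sV$ with $D\ne0$, we have
\[
\EE\,\theta_P=1+o(1)\qquad\text{and}\qquad\EE\,\theta_P\theta_{P'}\le(1+o(1))\,g(d(P,P')).
\]
\end{lemma}

\begin{proof}
For each element of $\Lambda\cap[0,Y)^2$, choose one increment $\delta=(0,m\beta,m\gamma)$ as in Lemma~\ref{L:lattice}(3). These increments are negligible compared with the sides $H^4$ and $H^6$ of $\sB$. Hence there is a set $\sB^+$, defined like $\sB$ with a slightly larger box, such that $\#\sB^+\sim\#\sB$ and $\sB\subseteq\sB^++\delta$ for all $\delta$. Since $\theta\ge0$, it suffices to bound the average over $\delta$ of $\theta_P\theta_{P'}(\ba+\delta)$, for each $\ba\in\sB^+$.

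Apply Lemma~\ref{L:squares} in each coordinate, with $r=c_0|D|$. The average is $1+o(1)$ times a product of local factors, indexed by the primes $p\notin S$ that divide $r$. If $e=v_p(r)$, then the factor at $p$ is the mean over $(n,n')\in\Lambda\bmod p^e$ of $\rho(n)\rho'(n')$. Here $\rho(n)$ and $\rho'(n')$ count the square roots modulo $p^e$ of $F_\ba(P)+mn$ and $F_\ba(P')+mn'$. For fixed $n$, Lemma~\ref{L:lattice}(2) shows that the mean of $\rho'(n')$ is the number of square roots of one residue modulo $p^k$. The mean of $\rho(n)$ is $1$. This proves the upper bound.

The first projection of $\Lambda$ is $r\Z$, for a bounded integer $r$ supported on $S$. Each element of $r\Z\cap[0,Y)$ lifts to $\Lambda\cap[0,Y)^2$, by Lemma~\ref{L:lattice}(1); choose one increment for each. By Lemma~\ref{L:squares}, the average of $\theta_P(\ba+\delta)$ over these increments is $1+o(1)$. Comparing $\sB$ with a slightly larger and a slightly smaller set gives the first estimate.
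\end{proof}

\begin{lemma}\label{L:gcd}
The sum of $g(d(P,P'))$ over the pairs in $\sV^2$ with $D\ne0$ is at most $(1+O(1/L)+o(1))(\#\sV)^2$.
\end{lemma}

\begin{proof}
Let $d$ be prime to $S$. We count the pairs with $d\mid d(P,P')$; there are none unless $d\ll T^2$. Fix $h_1=\gcd(d,x)$ and $h_2=\gcd(d,y)$, and put $h=h_1h_2$, so that $h=\gcd(d,xy)$. There are at most $\tau_3(d)$ choices for $(h_1,h_2)$, where $\tau_3$ is the ternary divisor function. Then:
\begin{itemize}
\item there are $\ll T^2/h$ choices for $(x,y)$, and $\ll(HT)^2$ for $z$;
\item there are $\ll T^2/d$ choices for the nonzero integer $D$, and each leaves $O(1)$ choices for $(x',y')$;
\item $z'$ is determined modulo $d/h$, which leaves $\ll(HT)^2h/d$ choices.
\end{itemize}
So the proportion of such pairs is $\ll\tau_3(d)/d^2$, uniformly in $d$ and $H$. For fixed $d$, the same count made modulo $d$ bounds the upper limit of this proportion by $4\tau_3(d)/d^2$. The factor $4$ accounts for the coprimality condition in $\sV$. The lemma follows by dominated convergence, because
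\[
\sum_{d\text{ prime to }S}\frac{g(d)\tau_3(d)}{d^2}=\prod_{p\notin S}\big(1+O(p^{-2})\big)=1+O(1/L).\qedhere
\]
\end{proof}

\subsection{Points on the same fiber}

\begin{lemma}\label{L:same}
The sum of $\EE\,\theta_P\theta_{P'}$ over the pairs in $\sV^2$ with $D=0$ is $o((\#\sV)^2)$.
\end{lemma}

\begin{proof}
The definition of $\sV$ shows that $D=0$ forces $(x',y')=(x,y)$. Since $\theta_P\ll(HT)^3$, the terms with $P'=P$ contribute $\ll(HT)^3\#\sV$. This is acceptable because $H=o(T)$.

Now fix $P$ and the form $a$, and let $n=z-z'\ne0$. Suppose that $F_\ba(P)=w^2$ and $F_\ba(P')=w'^2$. Then $(w,w')$ determines the values $b(x,y)$ and $c(x,y)$. Two integral quartic forms with the same value at $(x,y)$ differ by the product of an integral cubic form and a fixed linear form of size $\asymp T$. Hence the proportion of pairs $(b,c)$ with prescribed values is $\ll(H^4T^4)^{-1}(H^6T^4)^{-1}$.

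We count the possible triples $(w,n,w')$. There are $\ll(HT)^3$ choices for $w$. Let $n_0\asymp T^2$ be the part of $|xy|$ prime to $S$. Since $z$ is prime to $n_0$, the equation $F_\ba(P)=w^2$ determines $b(x,y)$ modulo $n_0$. The equation
\[
w'^2=w^2-n\big(z^2+zz'+z'^2+a(x,y)(z+z')+b(x,y)\big)
\]
then determines $w'^2$ modulo $nn_0$. A residue $A$ modulo $M$ has $\ll M^\varepsilon\gcd(A,M)^{1/2}$ square roots. So $w'$ lies in $\ll H^\varepsilon\gcd(w^2,n)T$ classes modulo $nn_0$. Each class contains
\[
\ll1+\frac{(HT)^3}{|n|T^2}\ll\frac{(HT)^2}{|n|}
\]
values of $w'$. The sum of $\gcd(w^2,n)/|n|$ over $0<|n|\ll(HT)^2$ is $\ll H^\varepsilon$. Thus there are $\ll H^{2\varepsilon}(HT)^5T$ triples.

Each triple has weight $\ll(HT)^6$, so the contribution of $P$ is
\[
\ll\frac{H^{2\varepsilon}(HT)^{11}T}{H^{10}T^8}=H^{1+2\varepsilon}T^4=o(\#\sV).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P:points}}\label{SS:proofpoints}
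Lemmas~\ref{L:moments}, \ref{L:gcd} and~\ref{L:same} give
\[
\EE N=(1+o(1))\#\sV,\qquad \EE N^2\le(1+O(1/L)+o(1))(\#\sV)^2.
\]
By Chebyshev's inequality, the proportion of $\ba\in\sB$ with $N(\ba)=0$ is at most $O(1/L)+o(1)$.

Now let $S$ be arbitrary. Enlarge it to a set $S'$ that contains all primes up to $L$, and impose no condition at the new primes. This is harmless, because every surface has the point $O$. Consider nested partitions of $D_{S'}$ into products of dyadic cubes and residue classes. By what we have shown, every point of $D_{S'}$ over $K$ lies in a cell in which the proportion of failures is at most $O(1/L)+o(1)$.

The maximal such cells are disjoint. The interiors of finitely many of them cover the compact set $K\times\prod_{p\in S'\setminus S}\Z_p^{13}$ up to a closed set of measure less than $1/L$. By equidistribution, the failures have upper density $O(1/L)$. Let $L\to\infty$. \qed

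\section{Torsion in the pencils of genus one}\label{S:torsion}

In this section we prove Theorem~\ref{T:torsion}. We keep its notation, and we write $\overline Q\in\calQ$ for the image of $Q$ and $E$ for the fiber through $Q$. Let $\Pi_P$ be the plane spanned by $T_PC$ and $\overline Q$.

\begin{lemma}\label{L:smooth}
For generic $P$ we have $Q\in U_P$.
\end{lemma}

\begin{proof}
The point $\overline Q$ is a smooth point of $\calQ$. Projection from it is a birational map $\calQ\dashrightarrow\PP^2$ that contracts only one ruling, so it maps $C$ birationally onto a plane curve. By biduality in characteristic $0$, the generic tangent line of this plane curve is a simple tangent, is transversal elsewhere, and avoids any given finite set. Hence $\Pi_P$ cuts out on $C$ the divisor $2P$ plus four distinct points. This says that the quartic $R$ is separable.
\end{proof}

If $Q\in C$, then $Q=\iota Q$ and there is nothing more to prove. So assume that $w(Q)\ne0$. Let $J$ be the Jacobian of $\Gamma_P(Q)$. It is an elliptic curve over $k(C)$, with the point $\sigma=\sigma_P(Q)$.

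\begin{lemma}\label{L:narrow}
The point $2\sigma$ lies in the identity component of the N\'eron model of $J$ at every $P_0\in C(k)$.
\end{lemma}

\begin{proof}
We show that at each $P_0$ either \S\ref{SS:narrow}(2) applies to $Q$ and $\iota Q$, or $J$ has reduction of type $I_2$. Choose an affine coordinate $t$ on the line of fibers, with $t(Q)=0$, that is finite at the finitely many points considered below. Write $F=F(t,z)$ and $P=(t_P,z_P)$. The plane $\Pi_P$ is $z=q_P(t)$, where $q_P$ has degree at most $2$ and
\begin{equation}\label{E:plane}
q_P(0)=z(Q),\qquad q_P(t_P)=z_P,\qquad q_P'(t_P)=\frac{dz}{dt}(P).
\end{equation}

In the first three cases we assume that $P_0\notin E$. Then $\overline Q$ does not lie in the tangent plane of $\calQ$ at $P_0$. So $\Pi_{P_0}$ is defined, and it is not that tangent plane.

\smallskip
\emph{Case 1: $\Pi_{P_0}$ contains the vertex.} This happens exactly when $T_{P_0}C$ is a ruling, that is, when $P_0$ is the node of a singular fiber $E'$. The preimages in $X$ of the planes $\Pi_P$ form a model whose special fiber is $E+E'$. The points $Q$ and $\iota Q$ are smooth points of this divisor, and both lie on $E$.

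\smallskip
\emph{Case 2: $\Pi_{P_0}$ misses the vertex and is not tritangent.} We use the model
\[
u^2=R_P(t):=F(t,q_P(t))/(t-t_P)^2.
\]
Its special fiber is integral, because $R_{P_0}$ is not a square. It is smooth at $Q$ and $\iota Q$, because $w(Q)\ne0$.

\smallskip
\emph{Case 3: $\Pi_{P_0}$ is tritangent.} Let $t_0,t_1,t_2$ be the coordinates of the three points of contact, with $t_0=t_{P_0}$. They are distinct because $X$ is general, and they are nonzero because $w(Q)\ne0$. The special fiber of $u^2=R_P(t)$ consists of two smooth rational curves that cross over $t_1$ and $t_2$. We claim that the model is regular at these two points.

Near $P_0$, the curve $C$ is a graph $z=\zeta(t)$, and $t_P-t_0$ is a local parameter. Let $\dot q$ be the derivative of $q_P$ with respect to this parameter at $P_0$. Differentiating~\eqref{E:plane} gives
\[
\dot q(0)=\dot q(t_0)=0,\qquad \dot q\,'(t_0)=\zeta''(t_0)-q_{P_0}''.
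\]
The last number is nonzero, since the contact at $P_0$ has order exactly $2$. As $\deg\dot q\le2$, it follows that $\dot q$ does not vanish at $t_1$ or $t_2$.

At a point of contact we have $F_t+F_zq_{P_0}'=0$, so $F_z\ne0$ there because $C$ is smooth. Therefore $\dot R=F_z\dot q/(t-t_0)^2$ is nonzero at $t_1$ and $t_2$. This proves the claim, and the reduction has type $I_2$.

\smallskip
\emph{Case 4: $P_0\in E$.} Write $F(0,z)=(z-e)(z-e')(z-e'')$, with $P_0=(0,e)$, and substitute $t=t_P\tau$. The polynomial $q_P(t_P\tau)$ has value $z(Q)$ at $\tau=0$. At $\tau=1$ it has value $z_P$ and derivative $(t\,dz/dt)(P)$. The function $t\,dz/dt$ on $C$ vanishes at $P_0$, because $dt/t$ has a pole there. Hence the coefficients of $q_P(t_P\tau)$ are regular at $P_0$, and the polynomial specializes to
\[
q(\tau)=e+(z(Q)-e)(\tau-1)^2.
\]
The model $u^2=F(t_P\tau,q_P(t_P\tau))/(\tau-1)^2$ therefore has special fiber
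\begin{equation}\label{E:limit}
u^2=(z(Q)-e)\,(q(\tau)-e')\,(q(\tau)-e'').
\end{equation}
The points $Q$ and $\iota Q$ specialize to the two smooth points with $\tau=0$.

If $e'\ne e''$, then the last two factors in~\eqref{E:limit} are coprime, and at least one of them has simple roots. So the special fiber is integral.

If $e'=e''$, then $e\ne e'$ because $E$ is not cuspidal. Thus $t_P$ is a local parameter at $P_0$, and the right hand side of~\eqref{E:limit} has two double roots $\tau_\pm\ne0,1$. We have $F_z(0,e')=0$, and hence $F_t(0,e')\ne0$. At $\tau_\pm$, the derivative of the quartic with respect to $t_P$ is $\tau_\pm F_t(0,e')/(\tau_\pm-1)^2\ne0$. So the model is regular, and the reduction has type $I_2$.
\end{proof}

\begin{lemma}\label{L:j}
The $j$-invariant of $J$ is nonconstant.
\end{lemma}

\begin{proof}
If $E$ is nodal, then Case 4 provides a place of type $I_2$. Suppose that $E$ is smooth. Case 1 occurs, and it shows that $j(E)$ is a value of $j(J)$. The curve~\eqref{E:limit} is smooth, and it is the \'etale double cover of $E$ obtained by adjoining $\sqrt{z-e}$. It is therefore isomorphic to $E/\langle(e,0)\rangle$. This holds for each of the three roots $e$.

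If $j(J)$ were constant, then $E$ would have three endomorphisms of degree $2$ with distinct kernels. They would generate three distinct ideals of index $2$ in a quadratic order. This is impossible, since such a ring has at most two homomorphisms to $\mathbb F_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torsion}]
The curve has genus $1$ by Lemma~\ref{L:smooth}. If $\sigma$ is torsion, then $2\sigma=0$ by Lemmas~\ref{L:narrow} and~\ref{L:j} and \S\ref{SS:narrow}(1).
\end{proof}

\section{The three pencils on a generic surface}\label{S:three}

\begin{definition}
Let $i\in\{0,1,2\}$. A point $Q$ of $X_\ba$ is \defi{$i$-good} if $Q\in U_i$ and $\sigma_i(Q)$ either has infinite order or is killed by $2$.
\end{definition}

\begin{proposition}\label{P:generic}
Let $\ba\in B(\CC)$ be generic, and let $X=X_\ba$.
\begin{enumerate}
\item Every point $Q\ne O$ of $X(\CC)$ is $i$-good for some $i$.
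\item For every $Q\in U_i(\CC)$ there is an index $j$ such that $\Gamma_i(Q)$ is not a member of pencil $j$, and all but countably many points of $\Gamma_i(Q)$ are $j$-good.
\item Let $Z$ be the set of points $Q$ such that, for some $i$, either $Q\notin U_i$ or $\sigma_i(Q)$ is torsion. Then $Z$ lies in a countable union of curves.
\end{enumerate}
\end{proposition}

\begin{proof}
All generic points of $B(\CC)$ are conjugate under automorphisms of $\CC$. By \S\ref{SS:family}, we may therefore assume that there are algebraically closed fields $k_0\subseteq k_1\subseteq\CC$ with the following properties: $X$ is a general surface over $k_0$, the point $P_1\in C(k_1)$ is generic over $k_0$, and $P_2$ is generic over $k_1$.

The points that are not $i$-good form a countable union of locally closed sets, namely $X\setminus U_i$ and the loci where $\sigma_i$ has exact order $n$, for $n\ge3$. Call these the \defi{$i$-bad strata}. The $0$-bad strata have dimension at most $1$ and are defined over $k_0$. The $1$-bad strata are defined over $k_1$.

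By Theorem~\ref{T:torsion}, for $i=1,2$ the $i$-bad strata contain no point of $X(k_{i-1})$ other than $O$. Hence they have dimension at most $1$, and each of them meets every curve defined over $k_{i-1}$ in a finite set.

In particular, a point that is neither $0$-good nor $1$-good lies in $X(k_1)$. It is then $2$-good unless it equals $O$. This proves (1).

For (2), suppose first that $i=0$. If $\Gamma_0(Q)$ meets every $1$-bad stratum in a finite set, take $j=1$. Otherwise $\Gamma_0(Q)$ is a component of the closure of such a stratum. It is then defined over $k_1$, and we take $j=2$. Suppose next that $i\ne0$. The image of $\Gamma_i(Q)$ in $X$ is singular at $P_i\notin X(k_0)$, so it is not defined over $k_0$. It therefore meets every $0$-bad stratum in a finite set, and we take $j=0$. In each case the members of pencils $i$ and $j$ have different degrees.

For (3), it suffices to show that no positive multiple of $\sigma_i$ vanishes on all of $U_i$. If one did, then the zero locus of $\sigma_i$ would be open and closed in $U_i$, because torsion subschemes are \'etale in characteristic $0$. But this locus is the nonempty curve $U_i\cap C$.
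\end{proof}

After a choice of embedding $\Q_v\hookrightarrow\CC$, the proposition applies to every generic point of $B(\Q_v)$. These points have full measure.

\section{The closure of the rational points}\label{S:closure}

From now on $S$ contains $\infty$ and at least one prime.

\begin{definition}
An open set $W\subseteq\calX(\Q_S)$ is \defi{filled} if $W\cap X_\ba(\Q_S)\subseteq\Omega_\ba$ for almost all $\ba$. We write $\sG$ for the union of all filled sets.
\end{definition}

A finite union of filled sets is filled. Hence every compact subset of $\sG$ has a filled neighborhood.

\subsection{Moving along a pencil}
Let $\xi_v\in U_i(\Q_v)$ be a point of the total space. Trivialize the Lie algebra of the relative Jacobian of pencil $i$, locally on the base of the pencil. For $Q$ near $\xi_v$ and small $u\in\Q_v$, put
\[
\phi_i(Q,u):=Q+\exp(u)\in\Gamma_i(Q)(\Q_v).
\]
This is analytic in $(Q,u)$.

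Suppose that $v=p$ is finite. The image of a small ball under $\exp$ has finite index in the Jacobian. So there are an even integer $M>0$ and a continuous function $\lambda_i$ near $\xi_p$ such that
\[
M\sigma_i(Q)=\exp(\lambda_i(Q)).
\]
We have $\lambda_i(Q)=0$ if and only if $\sigma_i(Q)$ is torsion. When several primes are involved, we use one $M$ for all of them. By~\eqref{E:shift},
\begin{equation}\label{E:lambda}
\lambda_i(\phi_i(Q,u))=\lambda_i(Q)+2Mu.
\end{equation}

\begin{lemma}\label{L:flow}
Let $Q\in\Omega_\ba\cap U_i(\Q_S)$, and suppose that $\sigma_i(Q_\infty)$ has infinite order. Let $Q'_\infty$ be any point of the connected component of $Q_\infty$ in $\Gamma_i(Q_\infty)(\R)$. For each prime $p\in S$, let $Q'_p=\phi_i(Q_p,u_p)$ with $u_p\in\lambda_i(Q_p)\Z_p$. Then $(Q'_v)_v\in\Omega_\ba$.
\end{lemma}

\begin{proof}
The maps $Q\mapsto Q+nM\sigma_i(Q)$ are continuous on $U_i(\Q_S)$ and preserve rational points. So $\Omega_\ba$ contains all the points $Q+nM\sigma_i(Q)$ with $n\in\Z$. Let $J$ be the Jacobian of $\Gamma_i(Q_\infty)$. It suffices to show that
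\[
\Z\to J(\R)^0\times\prod_{p\in S}\Z_p,\qquad n\mapsto(nM\sigma_i(Q_\infty),\,n)
\]
has dense image. Its projection to each of the two factors is dense. A connected group and a profinite group have no nontrivial common quotient, so the image is dense in the product.
\end{proof}

\subsection{Two pencils}

\begin{proposition}\label{P:open}
Let $\xi\in\calX(\Q_S)$ lie over $D_S$. Suppose that, for every $v\in S$, the point $\xi_v$ lies in $U_0\cap U_1$, and both $\sigma_0(\xi_v)$ and $\sigma_1(\xi_v)$ have infinite order. Then $\xi\in\sG$.
\end{proposition}

\begin{proof}
We have $yw\ne0$ at each $\xi_v$. Hence $x/y$ and $z/y^2$ are local coordinates on the surface there. The members of pencil $0$ are the level sets of $x/y$. Those of pencil $1$ are the level sets of $z/y^2-\kappa x/y$, where $\kappa=-c(1,0)/b(1,0)$. So the two pencils are transversal at $\xi_v$.

Choose a small $\delta>0$, less than $|\lambda_0(\xi_p)|_p$ and $|\lambda_1(\xi_p)|_p$ for all $p\in S$. By the inverse function theorem, $\xi$ has a neighborhood $W=\prod W_v$ with the following property. Any two points $Q,Q'\in W$ on the same surface are related by
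\[
Q'_v=\phi_1(\phi_0(Q_v,u_v),u'_v),\qquad |u_v|_v,\,|u'_v|_v<\delta.
\]
If $\delta$ and $W$ are small enough, then $|\lambda_0|_p$ and $|\lambda_1|_p$ exceed $\delta$ at all the points involved.

Suppose that $W$ contains a rational point $Q$ of $X_\ba$. The classes $\sigma_0(Q)$ and $\sigma_1(Q)$ have infinite order, as we see at any prime of $S$. By Lemma~\ref{L:flow}, $\Omega_\ba$ contains $(\phi_0(Q,u_v))_v$ whenever all $|u_v|_v<\delta$. Since $\sigma_1(Q)$ has infinite order, $\sigma_1$ is torsion at only countably many points of $\Gamma_0(Q)$. For all but countably many $u_\infty$ we may therefore apply Lemma~\ref{L:flow} again, with $i=1$. As $\Omega_\ba$ is closed, it contains $W\cap X_\ba(\Q_S)$.

Let $K\subseteq D_S$ be a compact neighborhood of the image of $\xi$ that lies in the image of $W$. By Proposition~\ref{P:points}, the part of $W$ over the interior of $K$ is filled.
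\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:measure}]
We may enlarge $S$ so that it contains $\infty$ and a prime. Equip the part of $\calX(\Q_S)$ over $D_S$ with the probability measure given by Haar measure on $D_S$ and by $\mu_S$ on the fibers. By Propositions~\ref{P:open} and~\ref{P:generic}(3), the open set $\sG$ has full measure.

Given $\eta>0$, there is thus a filled set $W$ of measure greater than $1-\varepsilon\eta$. Consider the points of $D_S$ whose fiber meets $W$ in a set of $\mu_S$-measure greater than $1-\varepsilon$. They form an open set of measure at least $1-\eta$. By equidistribution, the conclusion of the theorem holds for a set of $\ba$ of lower density at least $1-\eta$. Let $\eta\to0$.
\end{proof}

\subsection{Main Theorem}
It remains to reach the points of the set $Z$. We apply the next lemma once at the real place and once at $p$.

\begin{lemma}\label{L:escape}
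Let $X$ be the fiber over a generic point of $B(\Q_v)$, and let $G\subseteq X(\Q_v)$ contain the complement of $Z$. Suppose that for every $i$ and every $i$-good $Q\in X(\Q_v)$ there is a nonempty open set $I_i(Q)\subseteq\Gamma_i(Q)(\Q_v)$ such that
\[
I_i(Q)\cap G\ne\emptyset\quad\Longrightarrow\quad Q\in G.
\]
Then $G$ contains every point of $X(\Q_v)$ other than $O$.
\end{lemma}

\begin{proof}
Suppose that $Q\notin G$ and $Q\ne O$. By Proposition~\ref{P:generic}(1), $Q$ is $i$-good for some $i$, so $I_i(Q)$ misses $G$. By Proposition~\ref{P:generic}(2), there is an index $j$ such that $I_i(Q)$ contains uncountably many $j$-good points $Q'$ for which the curves $\Gamma_j(Q')$ are distinct. Each set $I_j(Q')$ misses $G$, and therefore lies in $Z$. Since these sets are uncountable, each $\Gamma_j(Q')$ is one of the countably many curves in Proposition~\ref{P:generic}(3). This is a contradiction.
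\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $S=\{\infty,p\}$. Fix a point of $D_S$ with both components generic, and let $X_\infty$ and $X_p$ be the corresponding surfaces over $\R$ and $\Q_p$. We show that
\begin{equation}\label{E:goal}
X_\infty(\R)\times X_p(\Q_p)\subseteq\sG.
\end{equation}
This suffices. Indeed, since $\calX\to B$ is proper, \eqref{E:goal} implies that our point of $D_S$ has a neighborhood whose whole preimage is filled. Finitely many such neighborhoods cover $D_S$ up to a set of arbitrarily small measure, and the theorem follows by equidistribution.

\smallskip
\emph{Step 1: the real place.} Fix $Q_p\in X_p(\Q_p)$ outside $Z$, and let
\[
G:=\{Q\in X_\infty(\R):(Q,Q_p)\in\sG\}.
\]
By Proposition~\ref{P:open}, $G$ contains the complement of $Z$. For $Q\in U_i(\R)$, let $I_i(Q)$ be the part in $U_i$ of the component of $\Gamma_i(Q)(\R)$ through $Q$.

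Suppose that $Q'\in I_i(Q)\cap G$, and choose a filled neighborhood $W'\times W_p$ of $(Q',Q_p)$ inside $U_i(\Q_S)$. For every $R\in\calX(\R)$ near $Q$, the component of $\Gamma_i(R)(\R)$ through $R$ meets $W'$. It does so in an open set, which contains a point where $\sigma_i$ has infinite order. Lemma~\ref{L:flow}, with $u_p=0$, shows that the product of $W_p$ with a neighborhood of $Q$ is filled. So Lemma~\ref{L:escape} applies, and $G$ contains every point other than $O$.

In particular, $G$ contains the compact set $C(\R)$. A real point near $O$ on a smooth fiber lies on the identity component of that fiber, and this component contains a point with $w=0$. Points on smooth fibers are dense, so the argument just given, with $i=0$, shows that $O\in G$. Hence $G=X_\infty(\R)$.

\smallskip
\emph{Step 2: the $p$-adic points other than $O$.} Now let
\[
G:=\{Q\in X_p(\Q_p):X_\infty(\R)\times\{Q\}\subseteq\sG\}.
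\]
By Step 1, $G$ contains the complement of $Z$.

For even $n$, the map $Q\mapsto Q+n\sigma_i(Q)$ sends each real component of a smooth member of pencil $i$ onto itself. Consequently,
\begin{equation}\label{E:slice}
X_\ba(\R)\times\{R'\}\subseteq\Omega_\ba\quad\Longrightarrow\quad X_\ba(\R)\times\{R'+n\sigma_i(R')\}\subseteq\Omega_\ba
\end{equation}
for all $R'\in U_i(\Q_p)$ and all even $n$. Passing to the closure, we may replace $R'+n\sigma_i(R')$ by $\phi_i(R',u')$, for any $u'\in\lambda_i(R')\Z_p$.

Let $Q\in X_p(\Q_p)$ be $i$-good. We define $I_i(Q)$ to be the set of points $\phi_i(Q,u)$, where $u$ is small and is restricted as follows.
\begin{itemize}
\item If $\sigma_i(Q)$ has infinite order, we require $|u|_p<|\lambda_i(Q)|_p$.
\item If $2\sigma_i(Q)=0$, we take $M=2$, so that $\lambda_i(Q)=0$, and we require $u\ne0$.
\end{itemize}
Suppose that $\phi_i(Q,u)\in G$ for one such $u$. For $R\in\calX(\Q_p)$ near $Q$, the point $R':=\phi_i(R,u)$ is near $\phi_i(Q,u)$. By~\eqref{E:lambda}, we have $|\lambda_i(R')|_p=|\lambda_i(Q)|_p>|u|_p$ in the first case. In the second case we have
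\[
|\lambda_i(R')|_p=|\lambda_i(R)+4u|_p=|u|_p,
\]
because $p$ is odd. In both cases $R=\phi_i(R',-u)$ with $-u\in\lambda_i(R')\Z_p$. It follows from~\eqref{E:slice} that $Q\in G$. By Lemma~\ref{L:escape}, $G$ contains every point other than $O$.

\smallskip
\emph{Step 3: the point $O$.} Scale the coordinates of a $p$-adic point other than $O$ so that $\max(|x|_p,|y|_p)=1$. Its fiber is then a Weierstrass cubic over $\Z_p$. The points with $|z|_p>1$, together with $O$, form a neighborhood of $O$. On a smooth fiber they form the kernel of reduction. Since $p$ is odd, this group is isomorphic to $\Z_p$, and it is topologically generated by any point with $|z|_p=p^2$.

The points of $X_p(\Q_p)$ with $|z|_p=p^2$ form a compact set, which lies in $G$ by Step 2. So its product with $X_\infty(\R)$ has a filled neighborhood, and this neighborhood contains the corresponding set on all nearby surfaces. With $i=0$, statement~\eqref{E:slice} allows multiplication by any integer congruent to $1$ modulo $4$, and these integers are dense in $\Z_p$. Since points on smooth fibers are dense, we conclude that $O\in G$. This proves~\eqref{E:goal}.
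\end{proof}

\begin{remark}\label{R:limits}
All three pencils are stable under $\iota$, so the maps $Q\mapsto Q+n\sigma_i(Q)$ fix the curve $C$ pointwise and multiply its normal direction by $2n+1$. For odd $p$ we can use them to approach $C$, as in Step 2. For $p=2$ we cannot. Moreover, approaching $C$ or $O$ at $p$ requires multipliers divisible by high powers of $p$. These are surjective on the real points of a curve of genus $1$, but they need not be surjective on its points over a second field $\Q_{p'}$. This is why, for a general set $S$, we obtain only Theorem~\ref{T:measure}.
\end{remark}

\end{document}
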